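\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\epsilon}
\newcommand{\Sdot}{\mathbf S_\bullet}
\newcommand{\TriCat}{\mathbf{TriCat}}
\newcommand{\Ab}{\mathbf{Ab}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
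\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HN}{HN}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mon}{mon}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{remark}[equation]{Remark}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{notn}[equation]{Notation}

\begin{document}

\title{The K-theory of derived categories fails at every singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Continuing work of Neeman, Schlichting and Muro-Raptis, we determine when higher K-theory can be recovered functorially from a derived category. For no $i\geq1$ does Quillen's $K_i$ of an exact category embed naturally in a functor of its bounded derived category; no localization axiom is assumed. Moreover, the obstruction occurs at every singularity. A finitely generated algebra over a perfect field is regular if and only if such an embedding exists for the schemes essentially smooth over it, and if and only if their K-groups inject into derivator K-theory. The proof uses the periodicity of singularity categories to construct local systems of perfect complexes on spheres of every dimension. As a corollary, a complex affine variety is smooth exactly when its K-groups inject into its derivator K-groups. Finally, we show that Raptis' connectivity estimate for higher derivators is sharp over every singular variety.
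\end{abstract}
\keywords{Triangulated categories, derivators, algebraic K-theory, singularities}
\maketitle

\tableofcontents

\section{Introduction}

Algebraic K-theory attaches a sequence of abelian groups $K_i(\cE)$ to an exact category $\cE$, and many of the tools for computing these groups are statements about complexes. The group $K_0(\cE)$ can be read off from the triangulated category $D^b(\cE)$. By \cite{TT90}, an exact functor which induces an equivalence of bounded derived categories induces isomorphisms on all K-groups. One therefore hopes for a construction of K-theory whose only input is the derived category. As Coley puts the question in \cite[\S1]{Col20}, we ask for a functor $K_\Delta$ from triangulated categories to spaces with
\begin{equation}\label{eq:question}
K(\cE)\simeq K_\Delta(D^b(\cE))\qquad\text{naturally in }\cE.
\end{equation}

There is real evidence in favor. Dugger and Shipley proved that derived equivalent rings have isomorphic K-groups \cite{DS04}. Neeman constructed functors on triangulated categories which contain the K-theory of every abelian category, and so of every regular ring, as a retract; see his survey \cite{Nee05}. The evidence against has been of two kinds. Schlichting proved in \cite{Sch02} that no functor satisfies both \eqref{eq:question} and a localization theorem. As Coley points out, this leaves \eqref{eq:question} itself undecided. In addition, particular candidates for $K_\Delta$ have the wrong $K_1$; see \cite{Vak01}, \cite{Bre11} and \cite{MTW15}.

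Derivators were proposed as a remedy. The derivator $\D_\cE$ records the derived categories of diagrams in $\cE$ as well as $D^b(\cE)$. Maltsiniotis defined its K-theory in \cite{Mal07} and conjectured additivity, localization, and that the comparison map $\mu\colon K(\cE)\to K(\D_\cE)$ is an equivalence. Additivity was proved by Cisinski-Neeman \cite{CN08}, and by Coley \cite{Col20} for all left pointed derivators. The map $\mu$ is bijective on $K_1$ by Muro \cite{Mur08}, surjective on $K_2$ by Raptis \cite{Rap22}, and split injective for abelian categories by Garkusha \cite{Gar06}. On the other hand, Muro and Raptis showed in \cite{MR11} that the comparison and localization conjectures cannot both be true.

Among rings, the all-degree results of Neeman and Garkusha apply to the regular ones. We show that for algebras over a perfect field this is the exact range of both programs. By a \emph{test scheme} over a ring $R$ we mean an open subscheme of the spectrum of a localization of some $R[x_1,\dots,x_N]$. Such a scheme is essentially smooth over $R$, so it has no singularities other than those of $R$.\ \\

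\noindent\textbf{Main Result. }(Theorems~\ref{thm:nofunctor} and \ref{thm:main}, Corollary~\ref{cor:complex})

\noindent For no $i\geq1$ is there a functor $\cK$ from triangulated categories to abelian groups with a natural injection $K_i(\cE)\to\cK(D^b(\cE))$. In particular, $K_\Delta$ does not exist.

\noindent Moreover, let $R$ be a finitely generated commutative algebra over a perfect field, and fix $i\geq2$. Then the following are equivalent:
\begin{enumerate}
\item $R$ is regular.
\item There are a functor $\cK$ and a natural map $K_i(\cE)\to\cK(D^b(\cE))$ which is injective on $K_i(Y)$ for every test scheme $Y$ over $R$.
\item The map $\mu\colon K_i(Y)\to K_i(\D_Y)$ is injective for every test scheme $Y$ over $R$.
\item The map $\mu$ is injective in all degrees for the single ring $R[t]$.
\end{enumerate}
Over $\mathbb C$, the ring $R[t]$ in (4) may be replaced by $R$.\ \\

That (1) implies the other conditions is the work of Neeman and Garkusha. The three converses and the first assertion are what we prove here. The functor $\cK$ is completely arbitrary: it need not satisfy additivity or localization, nor come from a space.

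The method is as follows. A local system of perfect complexes on the sphere $S^m$ has a monodromy class in $K_m$. When $m\geq2$, a derivator cannot see this class. We show that no functor of triangulated categories can see it either, once $m$ variables are adjoined to the ground field. The main difficulty is to produce nonzero monodromy from an arbitrary singularity. Local systems on $S^m$ arise from modules over the cochain algebra $\Lambda^m$, which is a ring of dual numbers with generator in degree $m$. The singularity category of a hypersurface is $2$-periodic, so it cannot distinguish $\Lambda^m$ from $\Lambda^{m+2}$. This lets us transport a class from the ordinary dual numbers $\Lambda^0$ to every even sphere. A Hochschild cocycle then shows that the transported class survives from the hypersurface to $R$.

Several ingredients have a history. The triangle in Theorem~\ref{thm:nofunctor} is that of Ferrand's example \cite{Fer05}, and Rizzardo-Van den Bergh \cite{RV15} used function fields as a source of exotic exact functors. That derivators only see $1$-truncated families of functors is the observation of To\"en-Vezzosi \cite{TV04}. The periodicity is Eisenbud's \cite{Eis80}. Detecting a singularity by a differential form of excessive degree goes back to Avramov and Vigu\'e-Poirrier \cite{AV92}, and it underlies the work on Vorst's conjecture in \cite{CHW08}, \cite{GH12} and \cite{KST21}. Our theorem resembles that conjecture, with spheres in place of the affine line.

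We begin by fixing notation for traces and recalling the positive results. We then prove that $K_\Delta$ does not exist, construct the classes attached to a singularity, and study their monodromy. We end with some consequences and the case of higher derivators.

\section{Preliminaries}\label{sec:prelim}

Throughout, $k$ is a field and $k_0$ is its prime field. Tensor products, products of schemes, dg categories and Hochschild homology are taken over $k_0$ unless marked otherwise. We write $\pm$ for signs which depend only on degrees.

For a small dg category $\cC$, let $K(\cC)$ be its nonconnective K-theory and $\HH(\cC)$ its Hochschild homology. We use the following standard facts; see \cite{Kel06}, \cite{TT90}, \cite{BGT13} and \cite{Lod98}. Both invariants are Morita invariant, commute with filtered colimits, and send exact sequences of dg categories to fiber sequences. An exact sequence remains exact after tensoring with a dg category \cite{Dri04}. Hochschild homology satisfies the K\"unneth formula, and Connes' operator $B$ is a derivation with respect to it. The Dennis trace $\tr\colon K\to\HH$ is natural and multiplicative, and sends a unit $z$ to $d\log z=z^{-1}dz$, where $dz=Bz$.

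All schemes are noetherian and separated. If $Y$ is quasi-affine, then $\Perf(Y)$ is the bounded derived category of the exact category $\Vect(Y)$ of vector bundles, and the two have the same groups $K_i$ for $i\geq0$. We write $Y\otimes\cC$ for $\Perf(Y)\otimes\cC$, and identify $Y\otimes\Perf(Z)$ with $\Perf(Y\times Z)$ up to Morita equivalence.

Our K-theory classes will be detected by one component of the trace. Let $A$ be a $k_0$-algebra, $M$ a complex of bimodules, and $A\ltimes M$ the split square-zero extension. The Hochschild complex of $A\ltimes M$ is graded by \emph{weight}, the number of tensor factors from $M$. A tensor of weight one is a unique rotation of a tensor which begins with $M$. So the weight one part is $S^1_+\otimes\HH(A;M)$, and its homology is
\[
\HH_*(A;M)\oplus B\,\HH_{*-1}(A;M).
\]
Projecting the Dennis trace to the second summand gives a homomorphism
\begin{equation}\label{eq:beta}
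\beta\colon K_i(A\ltimes M)\to\HH_{i-1}(A;M),
\end{equation}
natural in the pair $(A,M)$. It vanishes on classes coming from $K_i(A)$.

\begin{notn}
For $m\geq0$, let $\Lambda^m=k_0[\eps]/(\eps^2)$ with $\eps$ in cohomological degree $m$. The weight one part of $\HH_*(\Lambda^m)$ has basis $\eps,d\eps$. For $y\in K_i(\cC\otimes\Lambda^m)$, we write the weight one part of $\tr(y)$ as
\[
\alpha(y)\otimes\eps+\beta(y)\otimes d\eps,\qquad \beta(y)\in\HH_{i+m-1}(\cC).
\]
For $\cC=A$ and $m$ even, this agrees up to sign with \eqref{eq:beta} for $M=A[-m]$, because $B(b\otimes\eps)=Bb\otimes\eps\pm b\otimes d\eps$.
\end{notn}

We will often rescale $\eps$. Let $C$ be a dg algebra and $g\in C$ a cocycle of degree $a\leq m$. Then $\eps\mapsto g\otimes\eps$ defines a map $\Lambda^m\to C\otimes\Lambda^{m-a}$, and we denote the image of $y$ by $y_g\in K_i(\cC\otimes C\otimes\Lambda^{m-a})$. This map preserves weights and sends $d\eps$ to $dg\otimes\eps\pm g\otimes d\eps$. Hence
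\begin{equation}\label{eq:rescale}
\alpha(y_g)=\alpha(y)\otimes g\pm\beta(y)\otimes dg,\qquad \beta(y_g)=\pm\beta(y)\otimes g.
\end{equation}

Next we recall derivator K-theory. Let $\cC$ be a small stable $\infty$-category, and let $(\Sdot\cC)^\simeq$ be the simplicial space of objects in Waldhausen's construction. Passing to homotopy categories of diagrams replaces each of these spaces by its fundamental groupoid. Thus the comparison map is
\begin{equation}\label{eq:mu}
\mu\colon\Omega\big|(\Sdot\cC)^\simeq\big|\longrightarrow\Omega\big|\tau_{\leq1}(\Sdot\cC)^\simeq\big|=K(\D_\cC);
\end{equation}
see \cite[\S5]{Rap22}. For the bounded derived $\infty$-category of an exact category $\cE$, this is Maltsiniotis' map $K(\cE)\to K(\D_\cE)$. We write $\D_Y$ when $\cE=\Vect(Y)$.

\begin{theorem}[Theorem~50, \cite{Nee05}; \S7, \cite{Gar06}]\label{thm:positive}
Neeman's space $K({}^d\cT)$ is a functor of the triangulated category $\cT$, and there is a natural map $K(\cE)\to K({}^dD^b(\cE))$. If $\cE$ is abelian, then this map and $\mu\colon K(\cE)\to K(\D_\cE)$ are both injective on homotopy groups.
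\end{theorem}

If $Y$ is regular and quasi-affine, then vector bundles and coherent sheaves have the same K-theory by the resolution theorem \cite{Qui73}. By naturality, both maps are then injective for $\Vect(Y)$ as well.

\section{Invisible classes}

Let $\TriCat$ be the ordinary category of small triangulated categories and exact functors. We ask as little as possible of a K-theory defined on it.

\begin{defn}
A \emph{receptacle} for $K_i$ is a functor $\cK\colon\TriCat\to\Ab$ together with homomorphisms $\theta\colon K_i(\cE)\to\cK(D^b(\cE))$, natural for exact functors of exact categories. A class $x\in K_i(\cE)$ is \emph{invisible} if $\theta(x)=0$ for every receptacle.
\end{defn}

We do not assume that $\cK$ respects isomorphisms of functors, since this is automatic where we need it.

\begin{lemma}\label{lemma:iso}
If $\Phi_0,\Phi_1\colon D^b(\cE)\to\cT$ are isomorphic exact functors, then $\cK(\Phi_0)\theta=\cK(\Phi_1)\theta$ for every receptacle.
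\end{lemma}
\begin{proof}
Let $J$ be the groupoid with two uniquely isomorphic objects. Then $\cE\times J$ is an exact category, with two inclusions $j_0,j_1$ of $\cE$ and a projection $p$ to $\cE$. The functors $D^b(j_0)$ and $D^b(j_1)$ are injective on objects, and their images are disjoint and closed under shifts. Modify $\Phi_0D^b(p)$ on the objects in the second image, using the isomorphism $\Phi_0\cong\Phi_1$. This gives an exact functor $H$ with $HD^b(j_a)=\Phi_a$ for $a=0,1$. Thus $\cK(\Phi_a)\theta=\cK(H)\theta K_i(j_a)$, and $K_i(j_0)=K_i(j_1)$.
\end{proof}

Let $C^{[a,b]}(\cE)$ be the exact category of complexes concentrated in degrees $a\leq0\leq b$ and the degrees between. An exact functor $G\colon\cA\to C^{[a,b]}(\cE)$ has components $G^j\colon\cA\to\cE$. We put
\[
\overline G=\Tot\circ D^b(G)\colon D^b(\cA)\to D^b(\cE),\qquad G_*=\sum_j(-1)^jK_i(G^j).
\]

\begin{lemma}\label{lemma:euler}
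For every receptacle, $\cK(\overline G)\theta=\theta G_*$.
\end{lemma}
\begin{proof}
By naturality we may take $G$ to be the identity of $C^{[a,b]}(\cE)$. By additivity, $K_i$ of this category is a sum of copies of $K_i(\cE)$, one for each degree. It is therefore generated by the images of the following exact functors: the one placing an object $V$ in degree $0$, and those sending $V$ to the complex $V\xrightarrow{=}V$ in degrees $j,j+1$. After totalization, the first is isomorphic to the identity and the others to zero. The formula holds on each image by Lemma~\ref{lemma:iso}.
\end{proof}

Two derived categories are simple enough that exact functors out of them can be written down by hand. Let $F$ be a field. Every object of $D^b(F)$ is the sum of its shifted cohomology groups, and there are no maps between different shifts. So we have:
\begin{equation}\label{eq:field}
\parbox{0.85\textwidth}{An exact functor $\Phi$ out of $D^b(F)$ is determined up to isomorphism by the object $\Phi(F)$ and the ring homomorphism $F\to\End(\Phi(F))$.}
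\end{equation}

For the second, let $\cA_F$ be the abelian category of linear maps between finite-dimensional $F$-vector spaces. Its indecomposable objects
\[
X_1=(0\to F),\qquad X_2=(F\xrightarrow{=}F),\qquad X_3=(F\to0)
\]
form a short exact sequence. We call the resulting triangle in $D^b(\cA_F)$ \emph{basic}.

\begin{lemma}\label{lemma:triangle}
Let $Z_1\to Z_2\to Z_3\to\Sigma Z_1$ be a distinguished triangle in $D^b(\cE)$. Suppose we are given ring homomorphisms $F\to\End(Z_j)$ for which the three maps are $F$-linear. Then there is an exact functor $\Phi\colon D^b(\cA_F)\to D^b(\cE)$ with $\Phi(X_j)=Z_j$, inducing the given actions.
\end{lemma}
\begin{proof}
Put $X_{j+3}=\Sigma X_j$ and $Z_{j+3}=\Sigma Z_j$ for all $j\in\Z$. Every object of $D^b(\cA_F)$ is a finite sum of the $X_j$. We have $\End(X_j)=F$, the space $\Hom(X_j,X_{j+1})$ is spanned by a shift of a map in the basic triangle, and all other maps between the $X_j$ vanish. Consecutive maps in a distinguished triangle compose to zero. So our data define an additive functor $\Phi$ commuting with $\Sigma$.

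Consider a morphism in $D^b(\cA_F)$. After splitting off isomorphisms, it is a direct sum of maps $X_j^a\to X_{j+1}^b$. These are matrices over $F$ and can be diagonalized. Hence every distinguished triangle is isomorphic to a sum of contractible triangles and rotations of the basic triangle. The functor $\Phi$ sends each of these to a distinguished triangle.
\end{proof}

\begin{theorem}\label{thm:nofunctor}
Let $k$ be any field, $i\geq1$, and $F=k(s_1,\dots,s_i)$. The symbol
\[
\{1+\eps,s_2,\dots,s_i\}\in K_i(F[\eps]/(\eps^2))
\]
is nonzero and invisible. Hence no receptacle for $K_i$ has $\theta$ injective on all exact categories, and there is no functor $K_\Delta$ to pointed spaces, or to their homotopy category, satisfying \eqref{eq:question}.
\end{theorem}
\begin{proof}
Put $R=F[\eps]/(\eps^2)$. Let $\iota_0\colon F\to R$ be the inclusion. Let $\iota_1$ be the $k$-algebra map with $\iota_1(s_1)=s_1(1+\eps)$ which fixes the other $s_j$. In the derived category of finitely generated projective $R$-modules, consider the triangle
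\[
R\xrightarrow{\ \eps\ }R\xrightarrow{\ v\ }\operatorname{cone}(\eps)\longrightarrow\Sigma R.
\]
Let $F$ act through $\iota_0$ on the first and third terms, and through $\iota_a$ on the second. We have $\iota_1\equiv\iota_0$ modulo $\eps$, as well as $\eps\circ\eps=0$ and $v\circ\eps=0$. So the three maps are $F$-linear for both $a=0$ and $a=1$, and Lemma~\ref{lemma:triangle} gives exact functors $\Phi_0$ and $\Phi_1$.

Regard $X_j$ as the exact functor $W\mapsto W\otimes_FX_j$ from vector spaces to $\cA_F$. By \eqref{eq:field}, $\Phi_aD^b(X_2)$ is isomorphic to extension of scalars along $\iota_a$. Additivity gives $K_i(X_2)=K_i(X_1)+K_i(X_3)$. Therefore, for any receptacle,
\[
\theta K_i(\iota_a)=\cK(\Phi_a)\,\theta K_i(X_2)=\cK(\Phi_aD^b(X_1))\,\theta+\cK(\Phi_aD^b(X_3))\,\theta.
\]
The right side does not depend on $a$, by \eqref{eq:field} and Lemma~\ref{lemma:iso}. So $K_i(\iota_1)-K_i(\iota_0)$ takes invisible values. Its value on $\{s_1,\dots,s_i\}$ is the stated symbol.

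Applying $\beta$ to this symbol gives $\pm d\log s_2\cdots d\log s_i$, which is nonzero in $\Omega^{i-1}_F=\HH_{i-1}(F)$. Finally, if $K_\Delta$ existed, then $\pi_2K_\Delta$ would be a receptacle for $K_2$ with $\theta$ bijective.
\end{proof}

The functors in this proof are $k$-linear, so restricting to linear triangulated categories does not help. The proof does depend on having a nilpotent function, which a reduced variety lacks. Finding a replacement at an arbitrary singularity occupies the next section.

\section{Periodicity}\label{sec:periodicity}

\begin{theorem}\label{thm:classes}
Let $R$ be a finitely generated commutative algebra over a perfect field $k$, and suppose that $R$ is not regular. Then there is an integer $r\geq1$ such that, for every even $m\geq0$, there is a class
\[
y\in K_{r+1}(R\otimes\Lambda^m)\qquad\text{with}\qquad\beta(y)\neq0\in\HH_{r+m}(R).
\]
\end{theorem}

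We first work locally, in the following situation.

\begin{notn}\label{notn:local}
Let $k$ be either $\Q$ or a perfect field of characteristic $p$. Let $S$ be a non-regular local ring, essentially of finite type over $k$, with residue field $\kappa$. Write $S=P/I$ with $(P,\fm)$ regular local, essentially of finite type over $k$, and of minimal dimension. Then $0\neq I\subset\fm^2$. Choose $f\in I\setminus\fm I$ and put $A=P/(f)$, so that $S$ is a quotient of $A$.

Let $r$ be the transcendence degree of the fraction field of $P$ over $k$. All residue fields of $A$ have transcendence degree at most $r-1$. The module $\Omega_{P/k}$ is free of rank $r$, and since $P$ is local it has a basis $dz_1,\dots,dz_r$ with each $z_j$ a unit. Put
\[
\omega=d\log z_1\cdots d\log z_r\in\HH_r(A).
\]
Let $\cB$ be the dg category of right-bounded complexes of finitely generated free $A$-modules with bounded cohomology, so that $K(\cB)=G(A)$. Let $\cP\subset\cB$ consist of the bounded complexes, and let $\cS=\cB/\cP$ be the singularity category. Call a class in $K_i(A\otimes\Lambda^m)$ \emph{singular} if it maps to zero in $K_i(\cB\otimes\Lambda^m)$.
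\end{notn}

The form $\omega$ has larger degree than any nonzero form on a residue field of $A$. The first lemma expresses this in K-theory.

\begin{lemma}\label{lemma:seed}
There is a singular class $c\in K_{r+1}(A\otimes\Lambda^0)$ such that $\beta(c)$ is a multiple of $\omega$ by an element of $k_0^\times$.
\end{lemma}
\begin{proof}
Suppose first that $k$ has characteristic $p$. Let $\sigma=\{z_1,\dots,z_r\}\in K_r(A)$, and let $c$ be its external product with $1+\eps\in K_1(\Lambda^0)$. Then $\beta(c)=\pm\omega$.

By the theorem of Geisser-Levine \cite{GL00}, $K_r(F;\Z/p)$ embeds in $\Omega^r_F$ for every field $F$ of characteristic $p$. This group vanishes when $F$ is a residue field of $A$. Quillen's coniveau spectral sequence \cite{Qui73} now gives $G_r(A;\Z/p)=0$. So the image of $\sigma$ in $K_r(\cB)$ is divisible by $p$. Since $(1+\eps)^p=1$, the class $c$ is singular.

Now let $k=\Q$. The fiber $K^{\inf}$ of the Chern character $K(-)_\Q\to\HN(-)$ to negative cyclic homology satisfies cdh descent; see \cite{CHSW08} and \cite[Theorem~E]{LT19}. Hence so does the fiber $\cN(X)$ of the restriction $K^{\inf}(X\times\A^1)\to K^{\inf}(X)$ to $t=0$. We claim that if $X$ is of finite type over $A$ and its residue fields have transcendence degree at most $d$, then
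\begin{equation}\label{eq:vanishing}
\pi_j\cN(X)=0\qquad\text{for }j>d.
\end{equation}
If $X$ is regular, then $\HH_j(X\times\A^1)$ vanishes for $j>d+1$, and hence so does $\HN_j(X\times\A^1)$. The claim then follows from the homotopy invariance of K-theory. In general we use induction on $d$. By descent we may assume that $X$ is reduced. Choose a resolution $X'\to X$ which is an isomorphism outside a nowhere dense closed subset $Z$ with nowhere dense preimage $Z'$. Then $\cN(X)=\cN(X')\times_{\cN(Z')}\cN(Z)$, and the claim holds for $Z$ and $Z'$ by induction. This proves \eqref{eq:vanishing}.

Taking $X=\Spec A$ and $d=r-1$, we get $\pi_r\cN(X)=0$. The operator $B$ lifts to a map $\HH_r\to\HN_{r+1}$, and the element $B(t\omega)\in\HN_{r+1}(A[t])$ vanishes at $t=0$. So a nonzero integer multiple of it is the Chern character of a class $c_0\in K_{r+1}(A[t])$ which vanishes at $t=0$. Let $c$ be the image of $c_0$ under $t\mapsto\eps$. The Chern character lifts the Dennis trace, so $\beta(c)$ is the same multiple of $\omega$.

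It remains to show that $c_0$ dies in $K(\cB\otimes\Q[t])$. The category $\cB\otimes\Q[t]$ is Morita equivalent to the bounded derived category of finitely generated $A[t]$-modules. Indeed, $X\mapsto X[t]$ is fully faithful on it by flat base change. Moreover, a finitely generated $A[t]$-module $H$ has a resolution $0\to H_{j-1}[t]\to H_j[t]\to H\to0$ for large $j$, where $H_j=\sum_{l\leq j}t^lH_0$ and $H_0$ is a finite $A$-submodule generating $H$. By the homotopy invariance of G-theory, setting $t=0$ is therefore injective on $K_*(\cB\otimes\Q[t])$. As $c_0$ vanishes at $t=0$, it dies there.
\end{proof}

The complex of $A$-bimodules $A\otimes^L_PA$ has homology $A$ in degree $0$ and $(f)/(f^2)\cong A$ in degree $1$. So there is a triangle of bimodules
\begin{equation}\label{eq:chi}
A[1]\longrightarrow A\otimes_P^LA\longrightarrow A\xrightarrow{\ \chi\ }A[2].
\end{equation}
The class $\chi\in\HH^2(A;A)$ acts on $\HH_*(A)$ by the cap product. It also gives a map $\chi_X\colon X\to X[2]$ for each $X\in\cB$, whose fiber is $A\otimes^L_PX$. This fiber is perfect because $P$ is regular. Thus \emph{$\chi_X$ is invertible in $\cS$}.

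\begin{lemma}\label{lemma:periodicity}
Let $m\geq0$ be even, and let $c\in K_i(A\otimes\Lambda^m)$ be singular. Then there is a singular class $c'\in K_i(A\otimes\Lambda^{m+2})$ with $\chi\cap\beta(c')=\pm\beta(c)$.
\end{lemma}
\begin{proof}
Represent $\chi$ by maps $A\xleftarrow{\sim}M\to A[2]$ of complexes of bimodules. The formula $\cB_M(X,X')=\Hom_A(X,M\otimes_AX')$ defines a $\cB$-bimodule. The objects of $\cB$ are right-bounded complexes of free modules, so $\cB_M\to\cB$ is a quasi-isomorphism. We obtain dg functors
\[
\cB\otimes\Lambda^{m+2}\xleftarrow{\ \sim\ }\cB\ltimes\cB_M[-m-2]\longrightarrow\cB\otimes\Lambda^m
\]
which are the identity on objects and on the subcategory $\cB$. They restrict to $\cP$ and pass to the quotients. So we have a map of fiber sequences
\[
\begin{array}{ccccc}
K(A\otimes\Lambda^{m+2})&\longrightarrow&K(\cB\otimes\Lambda^{m+2})&\longrightarrow&K(\cS\otimes\Lambda^{m+2})\\
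\downarrow&&\downarrow&&\downarrow\\
K(A\otimes\Lambda^{m})&\longrightarrow&K(\cB\otimes\Lambda^{m})&\longrightarrow&K(\cS\otimes\Lambda^{m}).
\end{array}
\]

The functor $\cS\otimes\Lambda^{m+2}\to\cS\otimes\Lambda^m$ is the identity on $\cS$, and it sends the class of $\id_X\otimes\eps$ to that of $\chi_X\otimes\eps$. On the cohomology of the complex of maps $X\to X'$ it is therefore given by
\[
g+h\otimes\eps\longmapsto g+\chi_{X'}h\otimes\eps.
\]
This is bijective, since $\chi_{X'}$ is invertible in $\cS$. Hence the right vertical map is an equivalence.

A class is singular exactly when it is the boundary of a class in the right-hand column. So $c$ is the image of a singular class $c'$. The left vertical map is induced by the zigzag $A\ltimes A[-m-2]\leftarrow A\ltimes M[-m-2]\to A\ltimes A[-m]$, and the formula follows from the naturality of \eqref{eq:beta}.
\end{proof}

The singularity category of $S$ need not be periodic, and $\chi$ need not extend to $S$. It does extend once we take coefficients in $\kappa$, and that is enough.

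\begin{lemma}\label{lemma:detection}
Let $b\in\HH_{r+2j}(A)$ satisfy $\chi^j\cap b=\lambda\omega$ with $\lambda\in k_0^\times$. Then the image of $b$ in $\HH_{r+2j}(S)$ is nonzero.
\end{lemma}
\begin{proof}
The truncation $\tau_{\leq1}(S\otimes_P^LS)$ has homology $S$ and $I/I^2$. As in \eqref{eq:chi}, it defines a class $\chi'\in\HH^2(S;I/I^2)$. There is a map of $A$-bimodules $A\otimes_P^LA\to\tau_{\leq1}(S\otimes_P^LS)$. It shows that the restriction of $\chi'$ to $A$ is the image of $\chi$ under the map $A\to I/I^2$, $1\mapsto f$. Since $f\notin\fm I$, there is an $S$-linear map $I/I^2\to\kappa$ sending $f$ to $1$. It carries $\chi'$ to a class $\bar\chi\in\HH^2(S;\kappa)$ whose restriction to $A$ is the image of $\chi$.

Let $\partial_1,\dots,\partial_r\colon P\to\kappa$ be the derivations dual to $dz_1,\dots,dz_r$. They vanish on $\fm^2\supset I$, so they define classes in $\HH^1(S;\kappa)$. Put $\partial=\partial_1\cup\dots\cup\partial_r$, and let $b_S$ be the image of $b$. Using the pairings $\HH^n(-;\kappa)\otimes\HH_n(-)\to\kappa$ for $S$ and for $A$, we find
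\[
\langle\bar\chi^j\cup\partial,\,b_S\rangle=\pm\langle\partial,\,\chi^j\cap b\rangle=\pm\lambda\langle\partial,\omega\rangle=\pm\lambda\,(z_1\cdots z_r)^{-1}\neq0.
\]
The last equality holds because the shuffle product $dz_1\cdots dz_r$ is the antisymmetrization of $1\otimes z_1\otimes\dots\otimes z_r$.
\end{proof}

Two more lemmas take us from $S$ back to $R$. The first is a form of Vorst's localization argument \cite{Vor79}.

\begin{lemma}\label{lemma:denominators}
Let $\fp$ be a prime of a commutative $k_0$-algebra $R$, and let $m$ be even. If some $y\in K_i(R_\fp\otimes\Lambda^m)$ has $\beta(y)\neq0$, then so does some class in $K_i(R\otimes\Lambda^m)$.
\end{lemma}
\begin{proof}
By continuity we may replace $R_\fp$ by $R_g$ for some $g\in R$. Subtracting a class from $K_i(R_g)$, we may assume that $y$ vanishes at $\eps=0$.

Put $M=R_g[-m]$. The perfect complexes over $R$ which vanish after inverting $g$ are generated by the cone of $g$, and likewise over $R\ltimes M$. Since $M\otimes_R\operatorname{cone}(g)\simeq0$, extension of scalars identifies these two categories. Comparing localization sequences, we see that $y$ lifts to $K_i(R\ltimes M)$. Now $R\ltimes M$ is the colimit of copies of $R\otimes\Lambda^m$ along the maps $\eps\mapsto g\eps$. So $y$ is the image of a class $y'\in K_i(R\otimes\Lambda^m)$ under a map of square-zero extensions. By naturality $\beta(y')$ maps to $\beta(y)$, and so it is nonzero.
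\end{proof}

\begin{lemma}\label{lemma:basechange}
Let $k_1\subset k$ be fields of characteristic zero, $\mathbf t$ a transcendence basis of $k$ over $k_1$, and $R_1$ a commutative $k_1$-algebra. Then $\HH_*(R_1[\mathbf t])\to\HH_*(R_1\otimes_{k_1}k)$ is injective.
\end{lemma}
\begin{proof}
By the K\"unneth formula, $\HH_*(R_1[\mathbf t])$ is a free $k_1[\mathbf t]$-module. The map $k_1[\mathbf t]\to k$ is injective and ind-\'etale. By \'etale base change \cite{WG91}, the target is $\HH_*(R_1[\mathbf t])\otimes_{k_1[\mathbf t]}k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
In characteristic zero, write $R=R_1\otimes_{k_1}k$ with $R_1$ finitely generated over a finitely generated field $k_1$. The ring $R_1$ is not regular, since otherwise $R$ would be smooth. By Lemma~\ref{lemma:basechange} we may replace $R$ by $R_1$, which is essentially of finite type over $\Q$.

In either characteristic, choose a prime $\fp$ such that $S=R_\fp$ is not regular. We are then in the situation of Notation~\ref{notn:local}. Start with the class of Lemma~\ref{lemma:seed} and apply Lemma~\ref{lemma:periodicity} $m/2$ times. This gives $y\in K_{r+1}(A\otimes\Lambda^m)$ with $\chi^{m/2}\cap\beta(y)\in k_0^\times\omega$. By Lemma~\ref{lemma:detection}, the image of $y$ over $S$ has $\beta\neq0$. Lemma~\ref{lemma:denominators} completes the proof.
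\end{proof}

\section{Monodromy}\label{sec:monodromy}

From now on $m\geq2$, and it need not be even. The algebra $\Lambda^m$ is the algebra of normalized cochains on $S^m=\Delta^m/\partial\Delta^m$. It is thus the homotopy limit of the constant diagram of dg algebras with value $k_0$ indexed by $S^m$. For a dg category $\cC$, this gives a family of functors $\cC\otimes\Lambda^m\to\cC$ parametrized by $S^m$, and hence a map
\[
K(\cC\otimes\Lambda^m)\longrightarrow K(\cC)^{S^m}\simeq K(\cC)\oplus\Omega^mK(\cC).
\]

\begin{defn}
The \emph{monodromy} $\mon\colon K_i(\cC\otimes\Lambda^m)\to K_{i+m}(\cC)$ is the second component of this map.
\end{defn}

We first show that the classes of Section~\ref{sec:periodicity} lead to nonzero monodromy, and then that neither derivators nor triangulated categories can see it.

\begin{lemma}\label{lemma:nonzero}
Let $y\in K_i(\cC\otimes\Lambda^m)$ have $\beta(y)\neq0$. As $a$ ranges over the positive integers which are nonzero in $k_0$, the classes $\mon(y_{t^a})\in K_{i+m}(\cC\otimes k_0[t])$ have $k_0$-linearly independent Dennis traces.
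\end{lemma}
\begin{proof}
Monodromy is defined for $\HH$ in the same way, and it commutes with the trace. By the K\"unneth formula it has the form $\id\otimes\rho$, where $\rho$ is a linear functional on $\HH_{-m}(\Lambda^m)$. The natural map from a dg algebra to its Hochschild complex shows that $\rho(\eps)=\pm1$. For reasons of degree, $\rho$ kills $1$ and $d\eps$.

Grade $\HH_*(k_0[t])$ by giving $t$ and $dt$ degree one. The terms of weight $w$ in $\tr(y)$ contribute to $\tr(\mon(y_{t^a}))$ only in degree $aw$. So this element has no component of degree less than $a$. By \eqref{eq:rescale}, its component of degree $a$ is
\[
\pm\alpha(y)\otimes t^a\pm a\,\beta(y)\otimes t^{a-1}dt,
\]
which is nonzero. Elements whose lowest components lie in distinct degrees are linearly independent.
\end{proof}

We can adjust the degrees by multiplying with the punctured plane $U=\A^2\setminus\{0\}$ over $k_0$. Say that a scheme $Y$ \emph{has type $(i,m)$} if some $y\in K_i(Y\otimes\Lambda^m)$ has $\beta(y)\neq0$.

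\begin{lemma}\label{lemma:types}
If $Y$ has type $(i,m)$, then $Y\times U$ has types $(i-1,m)$ and $(i,m-1)$.
\end{lemma}
\begin{proof}
Cover $U$ by the charts $x_1\neq0$ and $x_2\neq0$, and let $g=(x_1x_2)^{-1}$ on their intersection. Write $\delta$ for the Mayer-Vietoris boundary maps in $K$ and in $\HH$. The function $g$ is not a sum of functions on the two charts, so $\delta g\neq0$ in $\HH_{-1}(U)$. By \eqref{eq:rescale}, the class $\delta(y_g)\in K_{i-1}((Y\times U)\otimes\Lambda^m)$ has
\[
\beta(\delta(y_g))=\pm\beta(y)\otimes\delta g\neq0.
\]
For the second type, let $\xi$ be a cocycle of degree one in the dg algebra $\End(\cO_U)$ which represents the \v Cech class of $g$. Its image in $\HH_{-1}(U)$ is $\pm\delta g$. So the image of $y_\xi$ in $K_i((Y\times U)\otimes\Lambda^{m-1})$ has $\beta=\pm\beta(y)\otimes\delta g$ as well.
\end{proof}

\begin{prop}\label{prop:derivator}
Let $Y$ be a quasi-affine $k_0$-scheme, $i\geq0$, and $y\in K_i(Y\otimes\Lambda^m)$. Then $\mu(\mon(y))=0$ in $K_{i+m}(\D_Y)$.
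\end{prop}
\begin{proof}
Let $\cC$ and $\cC'$ be the stable $\infty$-categories of perfect modules over $Y$ and over $Y\otimes\Lambda^m$. Our family of exact functors $\cC'\to\cC$ gives a map
\[
S^m\longrightarrow\Map_*\big((\Sdot\cC')^\simeq,\ \tau_{\leq1}(\Sdot\cC)^\simeq\big).
\]
The target is a space of maps into a levelwise $1$-truncated simplicial space, so it is $1$-truncated. Since $m>1$, the map is homotopic to a constant. Now realize, take loops, and evaluate on $y$. By \eqref{eq:mu}, we obtain a map $S^m\to\Omega^iK(\D_Y)$ which is homotopic to a constant and whose component in $K_{i+m}(\D_Y)$ is $\mu(\mon(y))$.
\end{proof}

A receptacle knows nothing about families of functors, so this argument does not apply to it. Instead we will encode the whole family in a single functor out of $D^b(F)$, for a function field $F$.

\begin{prop}\label{prop:invisible}
Let $Y$ be a quasi-affine $k_0$-scheme and $y\in K_0(Y\otimes\Lambda^m)$. Put $F=k_0(s_1,\dots,s_m)$ and $Y_F=Y\times\Spec F$. Then the image of $\mon(y)$ in $K_m(Y_F)$ is invisible.
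\end{prop}
\begin{proof}
Represent $y$ by a perfect module over $Y\otimes\Lambda^m$. Applying our family of functors to it gives a local system $L\colon S^m\to\Perf(Y)^\simeq$, with value $L_0$ at the base point. In the cohomology theory represented by $K(Y)$, the reduced class $[L]-[L_0]$ on $S^m$ is $\mon(y)$. Let $q\colon T^m\to S^m$ be the map from the torus which collapses the complement of an open disc.

\emph{Step 1: a strict model for $q^*L$.} Since $T^m=B\Z^m$, the local system $q^*L$ is an object of the derived category of $Y\times\Spec k_0[u_1^{\pm1},\dots,u_m^{\pm1}]$ whose pushforward to $Y$ is $L_0$. As $S^m$ is simply connected, each $u_j$ acts on $L_0$ as the identity in the homotopy category. In particular, the cohomology sheaves of $q^*L$ are coherent and supported where all $u_j=1$.

Such an object is represented by a bounded complex of coherent sheaves with the same support \cite[\S2]{Orl11}. This is a complex of modules over $\cO_Y\otimes Q$, where
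\[
Q=k_0[u_1,\dots,u_m]/\big((u_1-1)^\nu,\dots,(u_m-1)^\nu\big)
\]
for some $\nu$. Since $Y$ is quasi-affine, it has a right-bounded resolution by finite free $\cO_Y\otimes Q$-modules. Truncate this resolution canonically, far to the left. The new leftmost term is locally free over $\cO_Y$, because $L_0$ has finite Tor-amplitude. So $q^*L$ is represented by a bounded complex $V$ of vector bundles on $Y$, on which $Q$ acts by chain maps.

\emph{Step 2: two exact functors.} The ring $Q\otimes F$ is local with residue field $F$, and it acts on the pullback $V_F$ of $V$ to $Y_F$. There are two homomorphisms $F\to Q\otimes F$, given by
\[
\iota_0(s_j)=1\otimes s_j,\qquad\iota_1(s_j)=u_j\otimes s_j.
\]
They define exact functors $G_a(W)=W\otimes_{F,\iota_a}V_F$ from finite-dimensional $F$-vector spaces to bounded complexes of vector bundles on $Y_F$. Each $u_j$ is the identity of $V_F$ in the derived category, so the two actions of $F$ agree there. By \eqref{eq:field}, the functors $\overline{G}_0$ and $\overline{G}_1$ are isomorphic. By Lemmas~\ref{lemma:iso} and \ref{lemma:euler}, the homomorphism
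\[
(G_1)_*-(G_0)_*\colon K_m(F)\to K_m(Y_F)
\]
takes invisible values.

\emph{Step 3: a value of this homomorphism.} The top cell of the torus splits off stably. Choose a stable map $S^m\to\Sigma^\infty T^m_+$ whose composite with $q$ has degree one. Restriction along it gives maps $\int\colon E^0(T^m)\to\pi_mE$, natural in the spectrum $E$, with $\int q^*x=x$ for every reduced class $x$ on $S^m$.

Let $\ell$ be the local system of $F$-lines on $T^m$ on which the $j$th generator of $\Z^m$ acts by $s_j$, and put $\sigma=\int[\ell]\in K_m(F)$. By additivity, $(G_a)_*$ is the map induced by $G_a$ regarded as a functor to $\Perf(Y_F)$. Hence $(G_a)_*\sigma=\int[G_a\ell]$. By construction, $G_1\ell=\ell\otimes q^*L$ and $G_0\ell=\ell\otimes L_0$. Therefore
\[
(G_1)_*\sigma-(G_0)_*\sigma=\int[\ell]\cdot q^*\big([L]-[L_0]\big).
\]
The class $q^*([L]-[L_0])$ comes from the cohomology of $T^m$ relative to the complement of the disc. On this relative group, $[\ell]$ acts through its restriction to the disc, which is $1$. So the right side is the image of $\mon(y)$ in $K_m(Y_F)$.
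\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $R$ be a finitely generated commutative algebra over a perfect field, and fix $i\geq2$. The following are equivalent:
\begin{enumerate}
\item $R$ is regular.
\item There is a receptacle for $K_i$ such that $\theta$ is injective on $K_i(Y)$ for every test scheme $Y$ over $R$.
\item $\mu\colon K_i(Y)\to K_i(\D_Y)$ is injective for every test scheme $Y$ over $R$.
\item $\mu\colon K_j(R[t])\to K_j(\D_{R[t]})$ is injective for all $j$.
\end{enumerate}
If $R$ is not regular, the kernel in (4) fails to be finitely generated for infinitely many $j$.
\end{theorem}
\begin{proof}
If $R$ is regular, then so is every test scheme over $R$, and (2)--(4) follow from Theorem~\ref{thm:positive}. Suppose that $R$ is not regular, and let $r$ be as in Theorem~\ref{thm:classes}.

For each even $m\geq2$, choose $y\in K_{r+1}(R\otimes\Lambda^m)$ with $\beta(y)\neq0$. The classes $\mon(y_{t^a})\in K_{r+1+m}(R[t])$ lie in the kernel of $\mu$ by Proposition~\ref{prop:derivator}. By Lemma~\ref{lemma:nonzero}, their traces span an infinite-dimensional $k_0$-vector space. This disproves (4) and proves the last assertion.

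By Theorem~\ref{thm:classes}, $\Spec R$ has type $(r+1,i)$ or $(r+1,i+1)$. By Lemma~\ref{lemma:types}, the scheme $W=\Spec R\times U^N$ has type $(0,i)$ for $N=r+1$ or $N=r+2$. Let $y\in K_0(W\otimes\Lambda^i)$ have $\beta(y)\neq0$, and put
\begin{equation}\label{eq:witness}
Y=W\times\A^1,\qquad x=\mon(y_t)\in K_i(Y).
\end{equation}
Then $Y$ is a test scheme, $\tr(x)\neq0$ by Lemma~\ref{lemma:nonzero}, and $\mu(x)=0$ by Proposition~\ref{prop:derivator}. This disproves (3).

Finally, let $F=k_0(s_1,\dots,s_i)$. Then $Y_F$ is again a test scheme, and the image of $x$ in $K_i(Y_F)$ is invisible by Proposition~\ref{prop:invisible}. This image is nonzero, because $\HH_*(Y)\to\HH_*(Y_F)=\HH_*(Y)\otimes\HH_*(F)$ is injective. This disproves (2).
\end{proof}

\section{Further properties}

The variable $t$ served only to supply one new differential $dt$. A large ground field already contains one.

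\begin{cor}\label{cor:complex}
Let $k$ be a field of infinite transcendence degree over $\Q$, for example $\mathbb C$, and let $R$ be a finitely generated commutative $k$-algebra. Then $R$ is smooth if and only if $\mu\colon K_j(R)\to K_j(\D_R)$ is injective for all $j$. If $R$ is not smooth, the kernel fails to be finitely generated for infinitely many $j$.
\end{cor}
\begin{proof}
The smooth case follows from Theorem~\ref{thm:positive}. Otherwise write $R=R_1\otimes_{k_1}k$, where $k_1$ is a finitely generated field and $R_1$ is a non-regular finitely generated $k_1$-algebra. Send $t$ to an element of a transcendence basis of $k$ over $k_1$. By Lemma~\ref{lemma:basechange}, the resulting map $\HH_*(R_1[t])\to\HH_*(R)$ is injective. So the classes $\mon(y_{t^a})$ over $R_1[t]$ still have independent traces over $R$. They lie in the kernel of $\mu$ by naturality.
\end{proof}

Since every class we have constructed is detected by the Dennis trace, the obstruction is inherited by the invariants through which this trace factors.

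\begin{cor}
For no $i\geq1$ does $\mathrm{TC}_i$ or $\mathrm{THH}_i$ of the bounded derived $\infty$-category of $\cE$ embed naturally in a functor of the triangulated category $D^b(\cE)$.
\end{cor}
\begin{proof}
Composing such an embedding with the trace from $K_i$ gives a receptacle. The Dennis trace factors as $K\to\mathrm{TC}\to\mathrm{THH}\to\HH$, so this receptacle would not kill the invisible symbol of Theorem~\ref{thm:nofunctor}.
\end{proof}

Theorem~\ref{thm:classes} also has a consequence that does not mention triangulated categories. It follows from \cite[Theorem~1.1]{BL23} that, for a regular noetherian ring $R$ and $m\geq1$, the inclusion of $R$ in the cochain algebra $C^*(S^m;R)$ is an equivalence on connective K-theory. We obtain a converse.

\begin{cor}
Let $R$ be a finitely generated commutative algebra over a perfect field, and fix an even $m\geq2$. Then $R$ is regular if and only if $K_j(R)\to K_j(C^*(S^m;R))$ is surjective for all $j\geq0$.
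\end{cor}
\begin{proof}
We have $C^*(S^m;R)\simeq R\otimes\Lambda^m$. If $R$ is not regular, the class $y$ of Theorem~\ref{thm:classes} does not come from $K_*(R)$, because $\beta(y)\neq0$.
\end{proof}

We have not proved Theorem~\ref{thm:main} in mixed characteristic or over imperfect fields. The periodicity argument of Lemma~\ref{lemma:periodicity} needs only a hypersurface in a regular ring. What is missing in those cases is a substitute for Lemma~\ref{lemma:seed} and for the detection of its class. We also do not know whether $R[t]$ can be replaced by $R$ over every perfect field.

\section{$\infty$-categorical coda}

One might hope to repair derivator K-theory by retaining a little more homotopy. For $n\geq1$, Raptis associates to $\cC$ an $n$-derivator $\D^{(n)}_\cC$, whose values are the homotopy $n$-categories of diagrams in $\cC$. Its K-theory is
\[
K(\D^{(n)}_\cC)=\Omega\big|\tau_{\leq n}(\Sdot\cC)^\simeq\big|,
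\]
and $\mu$ factors through a comparison map $\mu^{(n)}\colon K(\cC)\to K(\D^{(n)}_\cC)$. By \cite[Theorem~5.5]{Rap22}, $\mu^{(n)}$ is bijective on $K_j$ for $j\leq n$ and surjective on $K_{n+1}$. Raptis expected this estimate to be best possible in general. We find that it is attained over every singular variety, so that no finite amount of coherence suffices there.

\begin{theorem}
Let $R$ be a finitely generated commutative algebra over a perfect field, and fix $n\geq1$. The following are equivalent:
\begin{enumerate}
\item $R$ is regular.
\item $\mu^{(n)}$ is bijective on $K_{n+1}(Y)$ for every test scheme $Y$ over $R$.
\item $\mu^{(n)}$ is injective on $K_j(R[t])$ for all sufficiently large $j$.
\end{enumerate}
Over a field of infinite transcendence degree over $\Q$, we may replace $R[t]$ by $R$ in (3).
\end{theorem}
\begin{proof}
If $R$ is regular, then $\mu^{(n)}$ is injective in all degrees on every test scheme, because $\mu$ factors through it. Together with Raptis' estimate, this gives (2) and (3).

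For the converse, replace $\tau_{\leq1}$ by $\tau_{\leq n}$ in the proof of Proposition~\ref{prop:derivator}. The mapping space there becomes $n$-truncated, so $\mu^{(n)}$ kills monodromy over $S^m$ whenever $m>n$. Suppose that $R$ is not regular. The class \eqref{eq:witness} with $i=n+1$ is then a nonzero element of the kernel of $\mu^{(n)}$, which disproves (2). The classes $\mon(y_t)\in K_{r+1+m}(R[t])$ for even $m>n$ disprove (3). The last statement follows as in Corollary~\ref{cor:complex}.
\end{proof}

\end{document}
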